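\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathcal{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Hitting Sets for Low-Degree Arithmetic Circuits\\ via Euclidean Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest Euclidean price that a tensor attains under linear substitutions, and use it to derandomize identity testing for general arithmetic circuits of low degree. Brute force tests an $n$-variate polynomial of degree $d$ on about $n^d$ points. Over characteristic zero, and for multilinear polynomials over every large field, we obtain the following results.
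\begin{itemize}
\item Our main result is an explicit hitting set of size $s^{O(\sqrt d\log^4 d)}$ for all circuits of size $s$ that compute a polynomial of degree at most $d$, for $2\le d\le(\log s)^{1/3}$. The depth, formal degree and constants of the circuit are unrestricted.
\item For larger degrees, up to $d=\log s$, we get explicit hitting sets of size $s^{d/(\log s)^{1/6-o(1)}}$.
\item For fixed $K$ and $d$, there is an explicit subspace of codimension $n^{O(K\sqrt d\log^4 d)}$ in the space of degree-$d$ forms in which every nonzero form needs circuits of size more than $n^K$.
\end{itemize}
The one non-elementary ingredient is OpenAI's Euclidean pricing theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}

Two problems have guided the study of arithmetic circuits: to exhibit a polynomial that small circuits cannot compute, and to exhibit a small set of points on which no nonzero small circuit vanishes (see \cite{SY10}). A set of this kind is called a \emph{hitting set}. It gives a deterministic black-box identity test. It is also a strong form of lower bound, since every nonzero polynomial that vanishes on it is hard.

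For a long time the first problem was attacked with ranks of coefficient matrices \cite{NW95,Raz09,LST21}. Kumar, Maheshwari and Sarma \cite{KMS13} carried this method to some non-multilinear models by maximizing the rank over substitutions, and proposed this as an approach to general circuits. In November 2026, preprints of Anthropic and OpenAI \cite{Cla26,OAI26} reached that model. They separate $\mathsf{VP}$ from $\mathsf{VNP}$, with lower bounds of up to $n^{\Omega(\log n/(\log\log n)^2)}$. OpenAI's proof replaces rank by a \emph{Euclidean price}, which Raz \cite{Raz26} has since used for exponential lower bounds against non-commutative circuits.

By Kabanets and Impagliazzo \cite{KI04}, such lower bounds give identity tests of subexponential time. In low degree this is of no help. Brute force already takes only $\binom{n+d}{d}$ evaluations, which is polynomial for fixed $d$, and the question is whether the exponent can be reduced. The generator of \cite{KI04} does not reduce it, however good the hardness. If it is built from an $m$-variate polynomial of constant degree $e$ and complexity more than $s$, then $m^e=\Omega(s)$. The composed polynomial has degree $de$, and testing it exhaustively costs $\Omega(m^{de})=\Omega(s^d)$. The generator of \cite{GKSS22} is more efficient, but needs hardness of exponential type, which is not known.

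In this work we maximize the price over linear substitutions, and show that this measure controls the support of every polynomial that has a small circuit. We prove the following.

\begin{theorem}[Main Result]\label{thm:main}
Let $2\le n\le s$ and $d\ge1$, and let $\F$ be a field with at least $n$ elements. There is an explicit set $\mathcal H\subseteq\F^n$ of size
\[
2^{O\left(\sqrt d\,\log^4(2d)\,(\log s+d^3)\right)}
\]
with the following property. Let $f$ be a nonzero $n$-variate polynomial of degree at most $d$ that has a circuit of size $s$. If $\F$ has characteristic $p>0$, assume that the individual degrees of $f$ are less than $p$. Then $f$ is nonzero at some point of $\mathcal H$.

In particular, $|\mathcal H|\le s^{O(\sqrt d\log^4 d)}$ for $2\le d\le(\log s)^{1/3}$.
\end{theorem}

Here \emph{explicit} means that the set can be listed with a number of field operations obeying the same bound as its size. Over $\mathbb Q$ the same holds for bit operations. The implied constants are absolute, and we have not tried to make them small.

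To our knowledge, no hitting set of size $s^{o(d)}$ was known for general circuits, even for constant $d$. Earlier hitting sets that beat brute force in this range need a structural restriction, such as a fixed order of the variables \cite{FS13}. Low-degree identity testing has also recently been used to prove circuit lower bounds \cite{CGGM26}.

Our next result extends the saving to logarithmic degree.

\begin{theorem}\label{thm:log}
In the setting of Theorem~\ref{thm:main}, if $(\log s)^{1/3}\le d\le\log s$, there is an explicit hitting set of size $2^{O(d\,(\log s)^{5/6}(\log\log s)^4)}$.
\end{theorem}

Read as a lower bound, Theorem~\ref{thm:main} replaces a single hard polynomial by a subspace that fills almost all of the ambient dimension.

\begin{corollary}\label{cor:subspace}
Let $\F$ have characteristic zero, and let $K\ge1$ and $2\le d\le(\log n)^{1/3}$. The $n$-variate forms of degree $d$ have a subspace, given by $n^{O(K\sqrt d\log^4d)}$ explicit linear equations, in which every nonzero form needs circuits of size more than $n^K$.
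\end{corollary}

We do not improve the best lower bound for a single explicit polynomial. Exponential lower bounds for general circuits remain open, and so do hitting sets whose exponent is independent of $d$.

The proof views $f$ as a tensor with $d$ blocks. We split the index of each block into digits, divide the digits into about $d$ groups, and pass to the monomials of least weight in each group. A hitting set can imitate this step at the cost of one guess per group. If most digits now take few values, hashing shrinks the blocks and we repeat. If not, many digits vary widely while the sum in their group is fixed, so each of them is tied to other digits. We choose these ties so that they cross some node of every parse tree. The price of $f$ is then too large for a small circuit.

Several ideas are borrowed. The routing in Lemma~\ref{lem:upper} is that of \cite{OAI26,Raz26}. Proposition~\ref{prop:sep} is a many-party form of the separation argument in OpenAI's work on matrix multiplication \cite{OAI26m}. Hashing modulo primes is standard \cite{KS01}, passing to successive faces of a polytope follows \cite{FGT16}, and the choice of ties uses multiplicative weights \cite{AHK12}.

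Section~\ref{sec:prelims} fixes notation and states the pricing theorem. Section~\ref{sec:tool} defines our measure and proves its properties. Section~\ref{sec:upper} bounds it for small circuits, and Section~\ref{sec:support} derives the consequence for their supports. Section~\ref{sec:hit} constructs the hitting sets. Three combinatorial lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:prelims}

Logarithms are to base two. A circuit has addition and multiplication gates of fan-in two, and its size is its number of gates. We allow input gates to be labelled by arbitrary affine forms, which only enlarges the class to be hit. Let $\K$ be the algebraic closure of $\F$.

We identify a tensor $f\in\K^{n_1}\otimes\dots\otimes\K^{n_d}$ with the polynomial $\sum_a f(a)\,x^{(1)}_{a_1}\cdots x^{(d)}_{a_d}$, and call its $d$ factors \emph{blocks}. For an integer $\lambda$, let $\C_\lambda$ be the class of tensors that have a circuit of size at most $2^\lambda$ over $\K$. A \emph{slice} of a tensor is obtained by fixing some indices. The class $\C_\lambda$ is closed under applying linear maps to blocks and under fixing blocks, since both are affine substitutions.

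A tensor $g$ is a \emph{degeneration} of $f$ if there are linear maps $B_\tau(\varepsilon)$, one for each index and with Laurent polynomial entries, such that $(\bigotimes_\tau B_\tau(\varepsilon))f$ is a polynomial in $\varepsilon$ with constant term $g$.

A \emph{binary tree} on a set $S$ is a rooted full binary tree whose leaves are the elements of $S$. We identify a node with the set of leaves below it.

A tensor is \emph{placed} in a Euclidean space $E$ if each index is assigned a point of $E$. Indices at the same point count as a single index, and indices of dimension one may be added or removed. A \emph{wire} of dimension $M$ is the tensor $\sum_{t\in[M]}e_t\otimes e_t$. For a finite set $\Sigma\subseteq E$ put $\delta(\Sigma)=\sqrt{2\pi}\;\mathbb E\max_{y\in\Sigma}\langle \gamma,y\rangle$, where $\gamma$ is a standard Gaussian vector. We use the following theorem in the form stated by Raz \cite[Section 4, Theorems 1 and 2]{Raz26}.

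\begin{theorem}[Euclidean pricing \cite{OAI26}]\label{thm:price}
For every field and every finite-dimensional $E$, there is a function $H$ on placed tensors, equal to $-\infty$ on zero tensors and to $0$ on nonzero scalars, such that:
\begin{enumerate}
\item For every finite $\Sigma\subseteq E$ with $|\Sigma|\ge2$, the function $F_\Sigma=2^{H/\delta(\Sigma)}$ on tensors placed in $\Sigma$ is a spectral point. That is, it is multiplicative under tensor products, additive under direct sums taken at all points of $\Sigma$, and does not increase when a linear map is applied at each point.
\item A wire of dimension $M$ between $y$ and $y'$ has price $\|y-y'\|\log M$.
\item For a fixed format and placement, each set $\{f: H(f)\le b\}$ is Zariski closed.
\end{enumerate}
\end{theorem}

We apply it over $\K$. By item 1, prices add under tensor products, and for tensors of the same format and placement in $\Sigma$,
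\begin{equation}\label{eq:sum}
H(f_1+\dots+f_M)\le\max_jH(f_j)+\delta(\Sigma)\log M.
\end{equation}
By items 1 and 3, the price does not increase under a degeneration that uses one map at each point.

\section{The Restricted Price \& Its Properties}\label{sec:tool}

Let $\Omega$ be a set of $N$ indices, called \emph{slots}, each ranging over $[m]$. Let $(v_\sigma)_{\sigma\in\Omega}$ be an orthonormal basis of $E=\mathbb R^\Omega$, and put
\[
\Sigma=\{\pm v_\sigma:\sigma\in\Omega\},\qquad \delta=\delta(\Sigma)\le\sqrt{4\pi\ln 2N},\qquad \kappa=\delta\log 4N.
\]
Fix a positive integer $w$.

A \emph{star} consists of a slot $\sigma$, its \emph{centre}, and a set of other slots, its \emph{leaves}, with integer weights $w_\tau\ge0$ that sum to $w$. The centre has weight $w_\sigma=w$ and position $y_\sigma=v_\sigma$. Each leaf has position $y_\tau=-v_\sigma$. A \emph{pattern} $P$ is a set of stars on disjoint slots, and slots outside its stars have weight zero.

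\begin{definition}[Restricted Price]
For a tensor $f$ on a set of slots that contains the stars of $P$, let
\[
H_P(f)=\sup_A H\Big(\big(\textstyle\bigotimes_\tau A_\tau\big)f\Big),
\]
where $A$ ranges over all tuples of linear maps $A_\tau:\K^m\to\K^{2^{w_\tau}}$ and slot $\tau$ is placed at $y_\tau$.
\end{definition}

Both $H_P$ and $|P|$ depend only on the weights and on the positions of the slots of positive weight. We call these data the \emph{type} of $P$. There are at most $\Pi=(2N(w+1))^N$ types.

\begin{proposition}\label{prop:mono}
If $g$ is a degeneration of $f$, or a slice of $f$ that fixes only slots of weight zero, then $H_P(g)\le H_P(f)$.
\end{proposition}
\begin{proof}
For a slice, use coordinate functionals on the fixed slots. For a degeneration, let $f(\varepsilon)=(\bigotimes B_\tau(\varepsilon))f$ and suppose that $H(Ag)>b$. The set of $\varepsilon$ with $H(Af(\varepsilon))>b$ is Zariski open and contains $0$, so it contains some $\varepsilon\ne0$. The maps $A_\tau B_\tau(\varepsilon)$ show that $H_P(f)>b$.
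\end{proof}

The next proposition says that a label shared by two points is worth almost a full wire, even when the rest of the tensor depends on the label.

\begin{proposition}\label{prop:sep}
Let $f_1,\dots,f_M$ have the same format and the same placement in $\Sigma\setminus\{\pm v_\sigma\}$. Let $Z=\sum_te_t\otimes e_t\otimes f_t$, with the first two indices at $v_\sigma$ and $-v_\sigma$. Then
\[
H(Z)\ge\min_tH(f_t)+2\log M-\kappa.
\]
\end{proposition}
\begin{proof}
Number the other points of $\Sigma$ from $1$ to $h=2N-2$. Choose $Q\in\{(2h+1)M,(2h+1)M+1\}$ not divisible by the characteristic, and a primitive $Q$-th root of unity $\xi$. Multiply $Z$ by the tensor $\sum_{j\in[Q]}e_j^{\otimes\Sigma}$, whose $F_\Sigma$-value is $Q$. Apply the following maps, where $a$, $b$ and $t_i$ range over $[M]$:
\begin{align*}
e_t\otimes e_j&\mapsto\textstyle\sum_a\xi^{j(a-2ht)}\,e_t\otimes e_a&&\text{at }v_\sigma,\\
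e_t\otimes e_j&\mapsto\textstyle\sum_b\xi^{-jb}\,e_t\otimes e_b&&\text{at }-v_\sigma,\\
e_j&\mapsto\textstyle\sum_{t_i}\xi^{2jt_i}\,e_{t_i}&&\text{at the $i$-th other point.}
\end{align*}
The sum over $j$ keeps, with the factor $Q$, exactly the terms in which $a-b+2\sum_i(t_i-t)$ is divisible by $Q$. This integer is less than $Q$ in absolute value, so it is zero.

Now scale by $\varepsilon^{ta-ht^2}$ at $v_\sigma$, by $\varepsilon^{-tb}$ at $-v_\sigma$, and by $\varepsilon^{t_i^2}$ at the $i$-th other point. On the surviving terms the total exponent is $\sum_i(t_i-t)^2$. The constant term therefore consists of the terms with all $t_i=t$ and $a=b$. Up to a scalar, it is $\bigoplus_tf_t$ times a wire of dimension $M$ between $v_\sigma$ and $-v_\sigma$. Hence
\[
H(Z)+\delta\log Q\ge\min_tH(f_t)+\delta\log M+2\log M,
\]
and $Q\le4NM$ gives the claim.
\end{proof}

Let $J$ be an ordered set of slots with weights $w_\tau$. A nonempty set $Y\subseteq[m]^J$ is \emph{regular} if, for each $\tau\in J$, every prefix of a member of $Y$ that stops just before $\tau$ is continued in $Y$ by exactly $2^{w_\tau}$ values at $\tau$.

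\begin{proposition}\label{prop:star}
Let $s_0$ be a star with centre $\sigma$ and leaves $J$. Let $Y\subseteq[m]^J$ be regular for its weights, and let $t:Y\to[m]$ be injective. Let
$Z=\sum_{\beta\in Y}e_{t(\beta)}\otimes e_\beta\otimes f_\beta$, with the first index in slot $\sigma$. For every pattern $P$ on the slots of the $f_\beta$,
\[
H_{P\cup\{s_0\}}(Z)\ge\min_\beta H_P(f_\beta)+2w-\kappa.
\]
\end{proposition}
\begin{proof}
Let $b<\min_\beta H_P(f_\beta)$. For each $\beta$, the tuples $A$ with $H(Af_\beta)>b$ form a nonempty Zariski open subset of an affine space. So one tuple $A$ serves all $\beta$.

At the centre, send the $|Y|=2^w$ vectors $e_{t(\beta)}$ to a basis. At a leaf $\tau$, apply a $2^{w_\tau}\times m$ Vandermonde matrix, in which any $2^{w_\tau}$ columns are independent. The images of the vectors $e_\beta$, $\beta\in Y$, form a basis of the tensor product of the leaf spaces. This follows by induction on $|J|$: the values at the first leaf give a basis there, and above each value lies a regular set on the other leaves.

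All leaves sit at $-v_\sigma$, so we may change basis there and obtain $\sum_\beta e_\beta\otimes e_\beta\otimes Af_\beta$. Now apply Proposition~\ref{prop:sep}.
\end{proof}

\section{Upper Bounds on the Price of Small Circuits}\label{sec:upper}

From now on $\Omega=[d]\times[c]$. Block $j$ is the space $(\K^m)^{\otimes c}$ and consists of the slots $\{j\}\times[c]$. A slot \emph{lies in} $S\subseteq[d]$ if its block does. For a pattern $P$, define the \emph{force} on $S$ by
\[
\Phi(S)=\sum_{\tau\text{ lies in }S}w_\tau y_\tau\in E.
\]

We begin with a standard decomposition.

\begin{lemma}\label{lem:decomp}
Let $f\in\C_\lambda$ have $d$ blocks. Let $\mathcal S$ be a family of subsets of $[d]$ that contains a node of every binary tree on $[d]$. Then $f=\sum_{S\in\mathcal S}f_S$, where $f_S$ has rank at most $2^\lambda$ as a matrix between the blocks in $S$ and the other blocks.
\end{lemma}
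\begin{proof}
Let $V_S$ be the tensor product of the blocks in $S$. From the polynomial at each gate, take the terms of degree one in every block of $S$ and degree zero in the other blocks. Let $U_S\subseteq V_S$ be the span of these parts, so that $\dim U_S\le2^\lambda$ and $f\in U_{[d]}$. For $|S|\ge2$, induction over the gates shows that $U_S\subseteq\sum U_{S'}\otimes U_{S''}$, summed over the partitions of $S$ into two nonempty sets.

Call $S$ \emph{covered} if every binary tree on $S$ has a node in $\mathcal S$. We claim that then $U_S\subseteq\sum_{T\in\mathcal S,\,T\subseteq S}U_T\otimes V_{S\setminus T}$. This is clear if $S\in\mathcal S$. Otherwise $|S|\ge2$, and in every partition of $S$ one of the two parts is covered, so the claim follows by induction. Take $S=[d]$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $f\in\C_\lambda$. Let $P$ be a pattern such that every binary tree on $[d]$ has a node $S$ with $\|\Phi(S)\|\ge2\lambda$. Then
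\[
H_P(f)\le2w|P|-\frac{\lambda^2}{4wN}+\delta d.
\]
\end{lemma}
\begin{proof}
Let $L=2w|P|\le2wN$ be the total weight of the slots. For any tuple $A$, the tensor $Af$ is in $\C_\lambda$. Decompose it by Lemma~\ref{lem:decomp}, with $\mathcal S=\{S:\|\Phi(S)\|\ge2\lambda\}$.

Fix $S\in\mathcal S$, write $\Phi=\Phi(S)$, and put $u=\Phi/(2L)$. Join each slot $\tau$ by a wire of dimension $2^{w_\tau}$ to the point $u$ if $\tau$ lies in $S$, and to the origin otherwise. Join $u$ to the origin by a wire of dimension $2^\lambda$. A rank factorization of $f_S$ gives linear maps at $u$ and at the origin that turn this product of wires into $f_S$. For a unit vector $y$ we have $\|y-u\|\le1-\langle y,u\rangle+\|u\|^2/2$. Therefore
\[
H(f_S)\le L-\langle\Phi,u\rangle+\frac{L\|u\|^2}2+\lambda\|u\|
\le L-\frac{\|\Phi\|^2}{8L}\le L-\frac{\lambda^2}{2L},
\]
where we used $\lambda\le\|\Phi\|/2$. There are at most $2^d$ terms, so \eqref{eq:sum} completes the proof.
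\end{proof}

\section{The Support of a Small Circuit}\label{sec:support}

Let $\lambda\ge d^3$ and $0<W\le\lambda$. We shall deal with blocks of dimension at most $2^W$. Put
\[
\ell=\lceil\log2d\rceil,\quad w=\lceil4\lambda/\sqrt d\,\rceil,\quad R=2^{2\ell w},\quad \mu=64\ell w,\quad m=2^\mu,\quad c=\lceil W/\mu\rceil.
\]
Since $m^c\ge2^W$, each block embeds in $(\K^m)^{\otimes c}$. Throughout this section we assume that $c>2^{36}\ell^2$. Put
\[
k=\lceil2^{34}\ell^2d/c\rceil,\qquad q=\lceil d/k\rceil,\qquad r=\lceil\log q\rceil,\qquad \eta=1/(2^{19}\ell).
\]
These choices give $c\le\sqrt d$, and hence $d>2^{72}$ and $N=cd\le d^{3/2}$. They also give
\[
2\le q\le\sqrt d,\qquad 1\le r\le\ell,\qquad w\le5\lambda/\sqrt d,\qquad 2\mu<W,\qquad c\mu\le2W.
\]

We need three combinatorial facts, which are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:groups}
Each layer $[d]\times\{b\}$ of $\Omega$ can be partitioned into at most $2k$ \emph{groups} of at most $q$ slots so that the following holds. For every $0\le i<r$ and every $S\subseteq[d]$ with $|S|\le\eta2^ik$, at most $87\eta^2ck+2d$ slots lie in $S$ and belong to a group that has more than $2^i$ slots lying in $S$.
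\end{lemma}

\begin{lemma}\label{lem:regular}
Let $J$ be an ordered set of at most $q$ slots, and let $X\subseteq[m]^J$ with $|X|\ge2^{2w}$. There are integer weights $w_\tau\ge0$ on $J$, with sum $w$, such that every colouring of $X$ with $\Pi$ colours has a monochromatic regular subset.
\end{lemma}

\begin{lemma}\label{lem:pieces}
Let $2\le a\le d$. For every binary tree on $[d]$, the set $[d]$ has a partition into at most $6d/a$ pieces of size at most $a$, each of which is a node or the difference of two nested nodes.
\end{lemma}

\subsection*{A Process on the Support}

Fix groups as in Lemma~\ref{lem:groups}, and a nonzero tensor $f$ on $\Omega$. The process below fixes all the slots. It keeps a nonzero tensor $g$ on the unfixed slots, initially $f$. It also keeps positive numbers $\omega_i(S)$ for $0\le i<r$ and $S\subseteq[d]$, initially $1$. It visits the groups in a fixed order, and treats a group $\Gamma$ in three steps.
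\begin{enumerate}
\item Keep only the entries of $g$ for which the sum of the values on $\Gamma$ is least among the support of $g$.
\item While some unfixed slot $\sigma\in\Gamma$ takes more than $R$ values on the support of $g$, form a star with centre $\sigma$ as described below.
\item Fix the remaining slots of $\Gamma$ to their values at some point of the support, and replace $g$ by this slice.
\end{enumerate}
Step 1 is a degeneration. After it, the sum of the values on the unfixed slots of $\Gamma$ is constant on the support of $g$, and slicing preserves this.

A star with centre $\sigma$ is formed as follows.

\paragraph{Ordering the slots.}
For $0\le i<r$, let $\mathcal A_i$ be the family of sets $S\subseteq[d]$ such that $\sigma$ lies in $S$ and at most $2^i$ slots of $\Gamma$ lie in $S$. Draw $S\in\mathcal A_i$ with probability proportional to $\omega_i(S)$. An unfixed slot $\tau\in\Gamma\setminus\{\sigma\}$ is \emph{$i$-risky} if it lies in $S$ with probability more than $1/4$. At most $4(2^i-1)$ slots are $i$-risky.

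Let $J_i$ be the set of slots that are $i'$-risky for some $i'\le i$, and let $J_r$ be the set of all unfixed slots of $\Gamma\setminus\{\sigma\}$. Thus $\emptyset=J_0\subseteq J_1\subseteq\dots\subseteq J_r$, and $|J_{i+1}|<16\cdot2^i$ for $0\le i<r$. Order $J_r$ so that every $J_i$ is an initial segment.

\paragraph{Choosing the leaves.}
For each value $t$ that $\sigma$ takes on the support, let $\alpha(t)\in[m]^{J_r}$ be the lexicographically least restriction of a support point with value $t$ at $\sigma$. The sum of the values is constant, so $\alpha(t)$ determines $t$. There are thus more than $R=2^{2\ell w}$ tuples $\alpha(t)$.

Since $r\le\ell$, there are an index $i<r$ and a tuple $\alpha_0\in[m]^{J_i}$ that the $\alpha(t)$ continue in at least $2^{2w}$ ways on $J=J_{i+1}\setminus J_i$. Let $X\subseteq[m]^J$ be the set of these continuations. For each $\beta\in X$, choose a value $t(\beta)$ such that $\alpha(t(\beta))$ begins with $(\alpha_0,\beta)$. The star has leaves $J$, with the weights that Lemma~\ref{lem:regular} gives for $X$. Its \emph{level} is $i$.

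\paragraph{Updating.}
For $S\subseteq[d]$, let $x_S\in[0,1]$ be the total weight of the leaves that lie in $S$, divided by $w$. For every $S\in\mathcal A_i$, multiply $\omega_i(S)$ by $\frac45(1+x_S)$. We say that the star is \emph{charged} to these sets $S$.

No leaf is $i$-risky, so the $\omega_i$-weighted mean of $x_S$ over $\mathcal A_i$ is at most $1/4$. Hence $\sum_S\omega_i(S)$ does not increase, and at all times
\begin{equation}\label{eq:pot}
\omega_i(S)\le2^d.
\end{equation}

\paragraph{Branching.}
Choose any $\beta\in X$. Fix $\sigma$ to $t(\beta)$ and $J_{i+1}$ to $(\alpha_0,\beta)$, and replace $g$ by the resulting nonzero slice $g_\beta$. The slots of $\{\sigma\}\cup J_{i+1}$ are \emph{spent}. A star of level $i$ spends at most $16\cdot2^i$ slots.

\medskip
We settle all choices other than that of $\beta$ by a fixed rule. A \emph{run} is a complete execution of the process, and the stars that it forms are its pattern. The next two lemmas show that some run has nearly the full price $2w|P|$, and that a run which spends many slots has large forces.

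\begin{lemma}\label{lem:lower}
Some run has a pattern $P$ with $H_P(f)\ge|P|(2w-\kappa)$.
\end{lemma}
\begin{proof}
We show by backward induction that every state of the process has a continuation whose new stars $P$ satisfy $H_P(g)\ge|P|(2w-\kappa)$. At the end, $g$ is a nonzero scalar and has price zero. Steps 1 and 3 are covered by Proposition~\ref{prop:mono}.

Suppose that a star $s_0$ is formed. Its weights, and the update of $\omega_i$, are determined before the branching. For each $\beta\in X$, induction gives a continuation from $g_\beta$, with pattern $P_\beta$. Colour $\beta$ by the type of $P_\beta$. By Lemma~\ref{lem:regular} there is a regular set $Y\subseteq X$ on which the type is that of a single pattern $P$.

For an assignment $\alpha$ to $J_{i+1}$, let $\nu(\alpha)=\sum_j\alpha_jm^{|J_{i+1}|-j}$, where $j$ runs over the positions in $J_{i+1}$. This function increases in the lexicographic order, and it is a sum of functions of single slots. We can therefore multiply each entry of $g$ by $\varepsilon^{\nu(\alpha)}$ using maps on single slots. At $\sigma$, multiply $e_{t(\beta)}$ by $\varepsilon^{-\nu(\alpha_0,\beta)}$ for $\beta\in Y$, and send all other basis vectors to zero. Since $\alpha(t)$ was lexicographically least, this degenerates $g$ to
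\[
\sum_{\beta\in Y}e_{t(\beta)}\otimes e_{\alpha_0}\otimes e_\beta\otimes g_\beta.
\]
Propositions~\ref{prop:mono} and~\ref{prop:star} give $H_{P\cup\{s_0\}}(g)\ge(|P|+1)(2w-\kappa)$. Continue the run with any $\beta\in Y$.
\end{proof}

\begin{lemma}\label{lem:force}
Suppose that a run spends more than $N/16$ slots. Then, for its pattern, every binary tree on $[d]$ has a node $S$ with $\|\Phi(S)\|\ge2\lambda$.
\end{lemma}
\begin{proof}
For some level $i$, the run forms more than $cd/(256\,\ell\,2^i)$ stars of level $i$. Put $a=\eta2^ik$. Then $2\le a\le d$, because $k\ge2^{34}\ell^2\sqrt d$ and $2^ik\le qk\le2d$. Apply Lemma~\ref{lem:pieces} to the given tree. Some piece $S$ contains the centres of more than
\[
\frac{cd}{256\,\ell\,2^i}\cdot\frac a{6d}=\frac{\eta ck}{1536\,\ell}>341\,\eta^2ck
\]
stars of level $i$. By Lemma~\ref{lem:groups}, all but $87\eta^2ck+2d$ of them are charged to $S$. As $\eta^2ck\ge d/16$, the number $M$ of stars of level $i$ charged to $S$ is at least $6d$.

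Let $x_1,\dots,x_M$ be their values of $x_S$. By \eqref{eq:pot}, and since $x\le\log(1+x)$ on $[0,1]$,
\[
\sum_jx_j\le d+M\log\tfrac54\le\frac M6+\frac M3=\frac M2.
\]
The component of $\Phi(S)$ in the direction of the $j$-th of these stars is $w(1-x_j)$, and the directions are orthogonal. By Cauchy--Schwarz,
\[
\|\Phi(S)\|^2\ge w^2M/4\ge24\lambda^2>(4\lambda)^2.
\]
Finally, $\Phi$ is additive, and $S$ is a node or a difference of two nested nodes. One of these nodes has force of norm at least $2\lambda$.
\end{proof}

\begin{theorem}\label{thm:run}
For every nonzero $f\in\C_\lambda$, some run spends at most $N/16$ slots.
\end{theorem}
\begin{proof}
Take the run from Lemma~\ref{lem:lower}, and suppose that it spends more than $N/16$ slots. Lemmas~\ref{lem:force} and~\ref{lem:upper} give
\[
\frac{\lambda^2}{4wN}\le\delta d+N\kappa.
\]
The left side is at least $\lambda/(20d)\ge d^2/20$. The right side is at most $9d^{3/2}(\log d)^{3/2}$. This is impossible for $d>2^{72}$.
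\end{proof}

\section{Hitting Sets for General Circuits}\label{sec:hit}

We first turn Theorem~\ref{thm:run} into a way of shrinking blocks. We keep the notation $\ell=\lceil\log2d\rceil$.

\begin{lemma}\label{lem:condense}
Let $\lambda\ge d^3$, $0<W\le\lambda$ and $|\F|\ge2^W$. Consider tensors with $d$ blocks of dimension at most $2^W$. There is an explicit family of $2^{O(\ell^3\sqrt d\,\lambda)}$ tuples $(A_1,\dots,A_d)$ of linear maps over $\F$ such that:
\begin{enumerate}
\item in each tuple, at least half of the maps go to spaces of dimension at most $2^{W/2}$, and the others are identity maps;
\item every nonzero $f\in\C_\lambda$ has a nonzero image under some tuple.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the parameters of Section~\ref{sec:support}. If $c\le2^{36}\ell^2$, use all tuples of coordinate functionals. There are at most $2^{dW}$ of them, and $dW\le dc\mu=O(\ell^3\sqrt d\,\lambda)$.

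Otherwise, fix $Z\subseteq\F$ of size $qm+1\le m^2\le2^W$. A tuple is specified by
\begin{itemize}
\item a partition of each layer into at most $2k$ groups of at most $q$ slots;
\item a set $T$ of at most $N/16$ slots;
\item a prime $p\le R^4=m^{1/8}$;
\item an element $z_\Gamma\in Z$ for each group $\Gamma$.
\end{itemize}
On a slot of $\Gamma$ use the map $e_a\mapsto z_\Gamma^a\,e_a$ if the slot is in $T$, and $e_a\mapsto z_\Gamma^a\,e_{a\bmod p}$ if it is not. At least half of the blocks have at most $c/8$ slots in $T$. On such a block, let $A_j$ be the tensor product of its slot maps. Its target has dimension at most $m^{c/8}p^c\le m^{c/4}\le2^{W/2}$. On the other blocks let $A_j$ be the identity.

There are at most $2ck=O(\ell^2d)$ groups, so the logarithm of the number of tuples is at most
\[
N\log(4k)+\mu+2ck\cdot2\mu=O(\ell^3\sqrt d\,\lambda).
\]

Now let $f\in\C_\lambda$ be nonzero. It suffices to make its image nonzero when the slot maps are applied in all blocks. Take the groups of Lemma~\ref{lem:groups} and the run of Theorem~\ref{thm:run}. Let $T$ be the set of spent slots, and let $\alpha\in[m]^\Omega$ be the assignment at the end of the run.

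A slot $\tau\notin T$ is fixed in Step 3, when it takes at most $R$ values on the current support. Choose $p$ so that, for every such $\tau$, none of these values other than $\alpha_\tau$ is congruent to $\alpha_\tau$. This excludes at most $NR\mu\le R^2$ primes, so a prime $p\le R^4$ is available.

Treat the $z_\Gamma$ as indeterminates and go through the groups in order. Let $g$ be the tensor with which the run enters $\Gamma$. Apply the slot maps of $\Gamma$ to $g$, and extract the coefficient of the image of $e_{\alpha|_\Gamma}$, including its power of $z_\Gamma$. The result is the sum of the slices of $g$ at those assignments $\beta$ to $\Gamma$ that have the same sum as $\alpha|_\Gamma$, agree with $\alpha$ on $T$, and are congruent to $\alpha$ elsewhere. If such a $\beta$ has a nonzero slice, then it survives Steps 1 and 2, so $\beta=\alpha|_\Gamma$ by the choice of $p$. The result is thus exactly the tensor with which the run leaves $\Gamma$.

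After the last group we reach $f(\alpha)\ne0$. So the image of $f$ is a nonzero polynomial in the $z_\Gamma$. Its individual degrees are at most $qm$, so it is nonzero for some choice of values in $Z$.
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $\lambda\ge\max(d^3,\log n)$ and $|\F|\ge n\ge2$. There is an explicit set of $2^{O(\ell^4\sqrt d\,\lambda)}$ points in $(\F^n)^d$ that hits every nonzero tensor of $\C_\lambda$ with $d$ blocks of dimension $n$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:condense} can be applied to any subset of the blocks. Indeed, fix the other blocks so that the slice is nonzero. This slice is in $\C_\lambda$, and if its image is nonzero then so is the image of the whole tensor.

Suppose that all blocks have dimension at most $2^W$. Apply the lemma repeatedly to the blocks whose dimension still exceeds $2^{W/2}$. Their number at least halves each time, and the tensor stays in $\C_\lambda$. The logarithm of the number of choices in this phase is
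\[
\sum_{j\ge0}O\big(\ell^3\sqrt{d/2^j}\,\lambda\big)=O(\ell^3\sqrt d\,\lambda).
\]
Start with $W=\log n$. After at most $\ell$ phases we have $W\le\lambda/\sqrt d$. Now try all tuples of coordinate functionals, of which there are at most $2^{\sqrt d\,\lambda}$.

Each sequence of choices composes to one linear functional on each block, that is, to a point of $(\F^n)^d$. For a nonzero tensor in $\C_\lambda$, some sequence keeps the tensor nonzero throughout. Each point is computed by multiplying $O(\ell^2)$ tuples of matrices of size at most $n\times n$. Over $\mathbb Q$, with $Z=\{0,\dots,qm\}$, all entries have bit length polynomial in $n$ and $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Nonzero constants are hit by the origin. Let $f$ have degree $e$ with $1\le e\le d$, and put
\[
\tilde f(x^{(1)},\dots,x^{(e)})=\sum_{I\subseteq[e]}(-1)^{e-|I|}f\Big(\sum_{j\in I}x^{(j)}\Big).
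\]
This keeps the terms of $f(x^{(1)}+\dots+x^{(e)})$ that involve all $e$ blocks, so $\tilde f$ is a tensor. Its entries are the coefficients of the degree-$e$ monomials of $f$, each multiplied by the factorials of the exponents in that monomial. By the assumption on the characteristic, $\tilde f\ne0$.

The polynomial $\tilde f$ has a circuit of size at most $2^e(s+3)$, so it lies in $\C_\lambda$ for $\lambda=\lceil\log s\rceil+d^3+2$. Lemma~\ref{lem:tensor} gives a point $(b_1,\dots,b_e)$ at which $\tilde f$ is nonzero. Then $f(\sum_{j\in I}b_j)\ne0$ for some $I$. Let $\mathcal H$ consist of all such sums, over all $e\le d$, all points of the set in Lemma~\ref{lem:tensor}, and all $I\subseteq[e]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Now $\tilde f\in\C_\lambda$ for $\lambda=2\lceil\log s\rceil+2$. Split its blocks into $O(d/d_0)$ batches of at most $d_0=\lfloor\lambda^{1/3}\rfloor$ blocks. The product of the sets that Lemma~\ref{lem:tensor} gives for the batches hits $\tilde f$. To see this, substitute one batch at a time, choosing a point that hits a nonzero slice on that batch. The logarithm of the size of the product is
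\[
O\big((d/d_0)\sqrt{d_0}\,\lambda\log^4\lambda\big)=O(d\,\lambda^{5/6}\log^4\lambda).
\]
Pass from $\tilde f$ to $f$ as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subspace}]
Take the forms that vanish on the set $\mathcal H$ of Theorem~\ref{thm:main} for $s=\lceil n^K\rceil$.
\end{proof}

The square root in Theorem~\ref{thm:main} comes from Lemma~\ref{lem:force}, where about $d$ orthogonal stars of weight $w$ give a force of about $w\sqrt d$. For fixed $d$, an explicit hitting set of size $s^{h}$ with $h<d/2$ yields, as in Corollary~\ref{cor:subspace}, a form of complexity $n^{\Omega(d/h)}$ that can be constructed in time $n^{O(d)}$. An exponent independent of $d$ would therefore give such forms of complexity $n^{\Omega(d)}$.

\appendix
\section{Proofs of the Combinatorial Lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:groups}]
In each layer, colour the slots independently and uniformly with $k$ colours. Fix $h=2^i$ and $S$ with $|S|\le\eta hk$. Let $D$ be the number of slots of one layer that lie in $S$ and share their colour with at least $h$ other such slots. Then $2^D$ is at most
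\[
\prod_{j\in[k]}\Big(1+\sum_{B\subseteq S,\ |B|>h}2^{|B|}\,\mathbf 1[\text{all slots of $B$ in this layer have colour }j]\Big).
\]
In the expansion of this product only terms with disjoint sets $B$ are nonzero, and their indicators are independent. For $b>h$ we have $\binom{|S|}b\le(e\eta k)^b$. Hence
\[
\mathbb E\,2^D\le\Big(1+\sum_{b>h}\tbinom{|S|}b(2/k)^b\Big)^k\le\exp\Big(k\sum_{b\ge2}(2e\eta)^b\Big)\le2^{87\eta^2k}.
\]
By independence and Markov's inequality, the sum of $D$ over the $c$ layers exceeds $87\eta^2ck+2d$ with probability at most $2^{-2d}$. There are fewer than $2^{2d}$ pairs $(i,S)$, so some colouring is good for all of them.

Cut each colour class into as few groups of size at most $q$ as possible. This leaves at most $k+d/q\le2k$ groups per layer, and it does not increase any intersection with $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
Put $\Lambda=\log(2\Pi)+q\log(\mu+1)$. We show by induction on $|J|$ that every nonempty $X$ admits weights in $\{0,\dots,\mu\}$ that have the colouring property and sum to at least $\log|X|-|J|\Lambda$. The case $J=\emptyset$ is trivial.

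For each value $a$ of the first slot, induction gives a weight vector for the fibre $X_a$. There are at most $(\mu+1)^q$ such vectors. So there is a set $B$ of values that share one vector and whose fibres have total size at least $|X|/(\mu+1)^q$. One of these fibres has size at least $|X|/(|B|(\mu+1)^q)$. The common vector therefore has sum at least
\[
\log|X|-\log|B|-q\log(\mu+1)-(|J|-1)\Lambda.
\]
Give the first slot the weight $\lfloor\log\lceil|B|/\Pi\rceil\rfloor\ge\log|B|-\log(2\Pi)$. In any colouring, each fibre over $B$ has a monochromatic regular subset, and at least $\lceil|B|/\Pi\rceil$ of these subsets have the same colour. This completes the induction.

Since $2N$, $w+1$ and $\mu+1$ are at most $\lambda$, we have $\Lambda\le4N\log\lambda$. As $\lambda\ge d^3$ and $d>2^{72}$,
\[
q\Lambda\le4d^2\log\lambda\le4\lambda/\sqrt d\le w.
\]
For $|X|\ge2^{2w}$ the weights thus sum to at least $w$. Lowering weights preserves the colouring property, so we can make the sum exactly $w$.
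\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pieces}]
Call a node \emph{big} if it has more than $a/2$ leaves. The root is big and no leaf is big. The minimal big nodes are disjoint and have size at most $a$, and there are at most $2d/a$ of them. Make each of them a piece.

The big nodes split into downward paths, each of which ends at the first node that has zero or two big children. There are at most $4d/a$ such paths. Every element outside the minimal big nodes lies in the difference of two consecutive nodes on one of the paths, and each such difference has size at most $a/2$.

Along each path, merge consecutive differences until their union first has size more than $a/2$, and then start a new piece. Each piece is a difference of nested nodes and has size at most $a$. At most one piece on each path has size at most $a/2$, and at most $2d/a$ pieces in all are larger. The total is at most $6d/a$.
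\end{proof}

\end{document}
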